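\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks]{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Ac}{\mathcal A}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Gc}{\mathcal G}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Sc}{\mathcal S}
\newcommand{\dd}{\mathfrak d}
\newcommand{\bB}{\mathbf B}
\newcommand{\bG}{\mathbf G}
\newcommand{\bJ}{\mathbf J}
\newcommand{\bM}{\mathbf M}
\newcommand{\bV}{\mathbf V}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\scal}[1]{\langle #1\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\supp}{supp}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
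\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title{Ergodic Gibbs measures for 1D NLS in a trap}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Gibbs measure of the defocusing equation $i\partial_tu=(-\partial_x^2+V)u+|u|^{\kappa-2}u$ on the line is ergodic, and in fact weakly mixing, when the trap $V$ grows like $|x|^s$ with $0<s<1/6$ and the power $\kappa$ is large enough. There is no noise, no damping and no genericity assumption. The linear flow is almost periodic, so thermalization is caused by the nonlinearity. The proof shows that the high-frequency part of the solution acts as a heat bath on the rest.
\end{abstract}

\maketitle
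\tableofcontents

\section{Introduction}

This paper concerns the long-time statistics of the defocusing nonlinear Schr\"odinger equation
\begin{equation}\label{NLS}
i\partial_tu=hu+|u|^{\kappa-2}u,\qquad h=-\partial_x^2+V(x),
\end{equation}
on the line, with a confining potential $V$. Its state of thermal equilibrium is the grand-canonical Gibbs measure, formally
\[
d\mu(u)=Z^{-1}\exp\Big(-\scal{u,hu}-\frac2\kappa\int_\R|u|^\kappa\Big)\,du .
\]
Since the work of Lebowitz, Rose and Speer \cite{LRS} and of Bourgain \cite{Bou}, such measures have been shown to be invariant in many settings. Burq, Thomann and Tzvetkov \cite{BTT} treated the harmonic trap. Dinh and Rougerie \cite{DR} treated general traps of order $|x|^s$, $s>1$, for a range of powers.

Invariance does not explain why $\mu$ should describe what is observed along a single solution. For that, time averages must equal averages over $\mu$, that is, the flow must be \emph{ergodic}. We prove ergodicity for potentials of the type considered in \cite{DR}, but of slower growth.

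\begin{assumption}\label{assu}
The potential $V\geq0$ is smooth and, for some $0<s\leq2$,
\[
V(x)\gtrsim\scal x^s\quad(|x|\geq1),\qquad |V^{(j)}(x)|\lesssim_j\scal x^{s-j}\quad(j\geq0).
\]
\end{assumption}

The ergodic theorems for Hamiltonian fields that we know from the literature use radiation to infinity. They concern linear systems \cite{LL,DKKS}, the integrable sinh-Gordon equation on the line \cite{McK}, or a finite system coupled to an infinite linear reservoir \cite{JP}. Other results add noise and damping to the equation, see e.g.\ \cite{Tol}.

In a trap nothing radiates to infinity. The spectrum of $h$ is discrete, and the linear flow conserves the modulus of every mode. KAM theory shows that some invariant tori survive a nonlinear perturbation, see \cite{GT} for the harmonic trap and \cite{BP} for recent results on the circle. Thermalization in traps has been studied numerically, for instance in \cite{BEM}. We know of no published proof of ergodicity for a Schr\"odinger equation with a power nonlinearity in a trap or on a compact domain.

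Our theorem applies, for example, to $V(x)=(1+x^2)^{1/14}$, at every temperature. Its main limitation is that $\kappa$ must be large. The threshold given by the proof is enormous, and the cubic equation is not covered. Some restriction on $s$ is necessary, because $\mu$ is not ergodic when $s>2/3$.

\section{Main results}

\subsection{The Gibbs dynamics}
We regard $L^2=L^2(\R;\C)$ as a real Hilbert space, with $\scal{f,g}=\operatorname{Re}\int\bar fg$. We write $D=-i\partial_x$ and fix
\[
\alpha=\frac1{10},\qquad \sigma=\frac s{10}.
\]

\begin{definition}[\textbf{Gibbs measure}]\mbox{}\\
Let $(\lambda_j,u_j)$ be the eigenvalues and normalized eigenfunctions of $h$. Let $\mu_0$ be the law of $\sum_j\lambda_j^{-1/2}\gamma_ju_j$, with $\gamma_j$ independent standard complex Gaussians. For $s\kappa>4$, let $\mu$ be the probability measure proportional to $\exp(-\frac2\kappa\int|u|^\kappa)\,d\mu_0$.
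\end{definition}

\begin{proposition}[\textbf{Invariant flow}]\label{pro:flow}\mbox{}\\
Let $V$ satisfy Assumption \ref{assu} and let $s(\kappa-1)>4$. For $\mu$-almost every $u_0$, equation \eqref{NLS} has a unique global solution $u(t)=\Phi_tu_0$ that is bounded on bounded time intervals and satisfies $u-e^{-ith}u_0\in C(\R;L^2)$. The flow $\Phi_t$ preserves $\mu$, and
\begin{equation}\label{moments}
\E\,\|\scal x^\sigma u\|_{C^\alpha([0,1]\times\R)}^q<\infty\qquad\text{for all }q<\infty.
\end{equation}
\end{proposition}

This follows from known arguments, which we give in Appendix \ref{app:flow}.

\subsection{Ergodicity}

\begin{theorem}[\textbf{Weak mixing of the Gibbs measure}]\label{thm}\mbox{}\\
For every $0<s<1/6$ there is $\kappa_0(s)$ with the following property. If $V$ satisfies Assumption \ref{assu} and $\kappa\geq\kappa_0(s)$, then $(\Phi_t,\mu)$ is weakly mixing. That is, if $F\in L^2(\mu)$ and $\theta\in\R$ satisfy $F\circ\Phi_t=e^{i\theta t}F$ for all $t$, then $F$ is constant. In particular, $\mu$ is ergodic.
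\end{theorem}

The theorems of Birkhoff and of Koopman and von Neumann give the following consequences.

\begin{corollary}[\textbf{Thermalization}]\mbox{}\\
Under the assumptions of Theorem \ref{thm}:

\noindent(1) For $G\in L^1(\mu)$ and $\mu$-almost every $u_0$, $\ \frac1T\int_0^TG(\Phi_tu_0)\,dt\to\int G\,d\mu$ as $T\to\infty$.

\noindent(2) For every probability measure $\nu\ll\mu$ and every bounded measurable $G$,
\[
\frac1T\int_0^T\Big|\int G\circ\Phi_t\,d\nu-\int G\,d\mu\Big|\,dt\to0 .
\]

\noindent(3) Almost surely, every amplitude $|\int\bar u_ju(t)|$ has lower limit $0$ and upper limit $\infty$ as $t\to\infty$. In particular, almost no solution is almost periodic.
\end{corollary}

\begin{remark}[Other equilibrium parameters]
A nonnegative chemical potential can be included in $V$. A change of temperature is absorbed by the scaling $u\mapsto\lambda^{2/(\kappa-2)}u(\lambda^2t,\lambda x)$, which preserves Assumption \ref{assu}. The theorem therefore holds at arbitrarily low temperature.\hfill$\diamond$
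\end{remark}

\begin{remark}[Stronger traps]
If $s>2/3$, then $\Tr h^{-2}<\infty$ \cite[Lemma A.1]{DR}. The renormalized mass $\sum_j(|\int\bar u_ju|^2-\lambda_j^{-1})$ is then a nonconstant element of $L^2(\mu_0)$. It is conserved by the Galerkin flows of Appendix \ref{app:flow}, whose Gibbs measures are bounded by $C\mu_0$, and hence by $\Phi_t$. So $\mu$ is not ergodic. We leave open the range $1/6\leq s\leq2/3$, as well as strong mixing.\hfill$\diamond$
\end{remark}

\subsection{Method of proof}
A typical field has size $\scal x^{-s/4}$, so for large $\kappa$ the nonlinearity is mostly felt near the origin. A wave of frequency $n$ crosses this region in time about $1/n$ and does not return before time $n^{2/s-1}$. Until then, the thermal wave packets of frequency $n$ arrive like independent noise. If they were exactly independent of the past, an eigenfunction $F$ could hardly depend on any one arriving or departing packet. It would then be almost annihilated by the Lie brackets of the corresponding vector fields. A five-wave resonance makes these brackets span all directions.

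The difficulty is that a distant packet exerts a polynomially small force on the solution. The flow may amplify this force exponentially in time, and we need polynomially long times. We cancel the force with a second family of packets, of much higher frequency $N$. Two ingredients make this possible. The first is that every solution of the linearized equation leaves a polynomially large trace at frequency $N$. The second is a trace inequality which bounds the divergence of the correction, although its derivative may be exponentially large.

Several of these ideas have precedents. Waves are used as a heat bath in \cite{JP}. The use of brackets goes back to H\"ormander \cite{Hor}. Regularized controls combined with Gaussian integration by parts are used for stochastic equations by Hairer and Mattingly \cite{HM}. The relation between Gibbs measures and Poisson brackets is the classical KMS condition, see \cite{AS}. Lemma \ref{lem:finite} is in the spirit of determining modes \cite{FP}, and the net argument of Lemma \ref{lem:local} comes from random matrix theory \cite{RV}.

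\subsection{Organization of the paper}
Section \ref{sec:packets} computes the resonant interaction of wave packets. Section \ref{sec:obs} proves the observability estimate, and Section \ref{sec:ibp} turns it into an integration by parts formula. Theorem \ref{thm} is proved in Section \ref{sec:mixing}. The appendices contain the construction of the flow, a propagation estimate and the trace inequality.

\section{Wave packets and resonant interactions}\label{sec:packets}

\subsection{Scales and the truncated equation}
From now on $0<s<1/6$. Fix
\[
11<a<\min\{12,\,2/s-1\}.
\]
The letter $C$ in a power of $R$, or in an expression $C\eta$, denotes an absolute constant. We fix $\eta>0$ so small that $C\eta<\min\{10^{-3},(a-11)/2\}$ for the finitely many constants that occur. For a large parameter $n$, set
\begin{equation}\label{scales}
T=n^a,\quad R=n^\eta,\quad \tau=T^{-3},\quad M=T^4,\quad N=T^{100/\eta},\quad \eps=N^{-500}.
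\end{equation}
Implicit constants may depend on $V,\kappa,\eta$, but not on $n$. An event is \emph{overwhelming} if its complement has probability $O(n^{-\infty})$. We write $\one_R$ for the indicator of $[-R,R]$. We fix a smooth even $0\leq\chi\leq1$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$.

We take
\[
\kappa_0(s)=21+\sigma^{-1}\big(3+10^5a\eta^{-2}\big).
\]
Let $\varrho(x)=R^{1/\kappa}\scal x^{-\sigma}$. Replace the potential energy density $|u|^\kappa/\kappa$ by $\chi(|u|/\varrho(x))|u|^\kappa/\kappa$, and let $\Nc(x,u)$ be its gradient in $u\in\R^2$. The $u$-derivatives of $\Nc$ satisfy $|\Nc^{(j)}|\lesssim\varrho^{\kappa-1-j}$. Hence, for $\kappa\geq\kappa_0$,
\begin{equation}\label{Nbound}
|\Nc^{(j)}(x,u)|\lesssim\big(R\one_{R/2}(x)+\eps^2\big)\scal x^{-2},\qquad 0\leq j\leq20 .
\end{equation}
The truncated equation $i\partial_tu=hu+\Nc(u)$ preserves its own Gibbs measure, which is bounded by $C\mu_0$ (Appendix \ref{app:flow}). Let $\Gc$ be the event that
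\[
\|\scal x^\sigma u\|_{C^\alpha(I\times\R)}\leq\tfrac12R^{1/\kappa}\quad\text{for every unit interval }I\subset[-2T,2T].
\]
It is overwhelming by \eqref{moments}. On $\Gc$ the two flows agree for $|t|\leq2T$, and so do the two potential energies. The two Gibbs measures therefore differ by $O(n^{-\infty})$ in total variation.

\emph{Until Section \ref{sec:end}, the symbols $\Phi_t$, $\mu$ and $\E$ refer to the truncated equation.}

By \eqref{Nbound}, the truncated flow is defined for every $L^2$ perturbation of a typical datum. We write $\partial_f$ for the derivative with respect to the datum in the direction $f$, and $\nabla$ for the $L^2$ gradient. The function $v=\partial_fu$ solves
\begin{equation}\label{lin}
\partial_tv=-ihv+Av,\qquad A(t)=-i\Nc'(u(t)).
\end{equation}
Since $\Nc'$ is symmetric, $\scal{v_1,iv_2}$ is constant for any two solutions. Thus the flow is symplectic.

We use Fujiwara's estimate $\|e^{-ith}\|_{L^1\to L^\infty}\lesssim|t|^{-1/2}$ for small $|t|$ \cite{Fuj}. It implies \cite{KT} the Strichartz estimate on $[0,t_1]$,
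\begin{equation}\label{Str}
\|v\|_{\Sc}\lesssim(1+t_1)\big(\|v(0)\|_2+\|(\partial_t+ih)v\|_{L^1L^2}\big),\qquad \Sc=C_tL^2_x\cap L^4_tL^\infty_x .
\end{equation}
Finally, for Schwartz $e$, Gaussian integration by parts gives
\begin{equation}\label{IBP}
\E[\partial_eG]=\E[G\,H_e],\qquad H_e(u)=2\scal{he,u}+2\scal{e,\Nc(u)}.
\end{equation}
We set $\partial_e^*G=G\,H_e-\partial_eG$.

\subsection{Wave packets}
The following lemma is proved in Appendix \ref{app:escape}. It is where the condition $a<2/s-1$ is used.

\begin{lemma}[\textbf{Fast waves do not return}]\label{lem:escape}\mbox{}\\
Let $\beta\in C_c^\infty(\R\setminus\{0\})$. Uniformly for $k\geq n$ and $R^2/(2k)\leq|t|\leq4T$,
\[
\|\one_Re^{-ith}\beta(D/k)\one_R\|_{L^2\to L^2}=O(k^{-\infty}).
\]
\end{lemma}

Taking adjoints and summing over dyadic $k$, we obtain
\begin{equation}\label{high}
\|\one_R(1-\chi(D/M))e^{-ith}\one_R\|=O(n^{-\infty}),\qquad \tau\leq|t|\leq4T .
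\end{equation}

Fix $0\leq\varphi\in C_c^\infty(-1,1)$ with $\varphi(0)>0$. Take a frequency $k\geq n$, a width $k^{-\eta}\leq\ell\leq1$ and a center $(t_c,y)$ with $|y|\leq R/2$. The associated \emph{packets} are
\[
g_j(t)=e^{-i(t-t_c)h}\Big[e^{ijk(x-y)}\varphi\Big(\frac{x-y}\ell\Big)\Big],\qquad j\in\{1,3,4\}.
\]
They satisfy $\|g_j\|_2\lesssim1$, $\|h^{1/2}g_j\|_2\lesssim k$ and $\|hg_j\|_2\lesssim k^2$. Their \emph{slot} is the time interval centered at $t_c$ of length
\[
\delta=R^2/k .
\]

We call a free wave \emph{absent} on a time interval if it is $O(n^{-\infty})$ there, uniformly for $|x|\leq R$. By Lemma \ref{lem:escape} and interpolation with $H^1$, both $g_j$ and $hg_j$ are absent outside the slot, for $|t-t_c|\leq4T$. Consequently, if two packets $g,g'$ of frequency $k$ have central times at a distance between $\delta$ and $2T$, then
\begin{equation}\label{orth}
\scal{hg,g'}=O(n^{-\infty}).
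\end{equation}

For $|t-t_c|\leq k^{-1/2}$ we have, uniformly in $x$,
\begin{equation}\label{shape}
g_j=e^{ijk(x-y)-ij^2k^2(t-t_c)}\Big[\varphi\Big(\frac{x-y-2jk(t-t_c)}\ell\Big)+O(k^{-1/3})\Big].
\end{equation}
Indeed, after a Galilean transformation, the bump solves the linear equation with an error $O(\ell^{-3}+k^{s/2})$ in $H^1$. Since $V'$ is bounded, the $H^1$ energy estimate gives \eqref{shape}.

\subsection{The five-wave interaction}
Let the packets have their slot at the end of a window $I=[0,t_+]$, where $\delta\leq t_+\leq k^{-1/2}$. Set
\[
\|f\|_{\Ac}=\|f\|_2+\|e^{-ith}f\|_{L^\infty(I\times\R)}.
\]

\begin{lemma}[\textbf{Short-time derivatives}]\label{lem:short}\mbox{}\\
Let $1\leq j\leq15$, let $\|f_1\|_\Ac,\dots,\|f_j\|_\Ac\lesssim1$, and write, for $t\in I$,
\[
\partial_{f_1}\cdots\partial_{f_j}u(t)=\one_{j=1}\,e^{-ith}f_1+\omega(t).
\]

\noindent(1) We have $\|e^{ith}\omega(t)\|_\Ac\lesssim R^C$. If one direction is bounded only in $L^2$, then $\|\omega(t)\|_2\lesssim R^C$.

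\noindent(2) If some $e^{-ith}f_i$ is absent on $I$, both bounds improve to $O(\eps)$.

\noindent(3) If some $f_i$ is a multiple of one of the packets at time $0$, both bounds gain a factor $\delta^{1/2}$.

\noindent Items (1) and (2) also hold for the backward flow from $t_+$.
\end{lemma}

\begin{proof}
Differentiate Duhamel's formula. The source for $\omega$ is $\Nc'(u)\omega$ plus terms in which some $\Nc^{(i)}(u)$ acts on free waves and on derivatives of lower order. By \eqref{Nbound}, multiplication by $\Nc^{(i)}(u)$ maps $L^\infty$ to $L^1\cap L^2$, and $L^2$ to $L^2$, with norm $O(R)$. Apply unitarity and the dispersive estimate. The term $\Nc'(u)\omega$ is absorbed because $R|I|^{1/2}\ll1$, and (1) follows by induction on $j$.

In case (2), the same induction shows that all the other source terms are $O(R^C\eps^2)$. In case (3), this applies before the slot, and the remaining time integral has length $\delta$.
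\end{proof}

By \eqref{Str}, these derivatives also exist when two directions are only in $L^2$. We use this fact only qualitatively.

Define
\begin{equation}\label{Z}
Z(u)=\int_I\int_\R\bar g_4\,\Nc(u(t))\,dx\,dt=i\Big[\int_\R\bar g_4(t)u(t)\,dx\Big]_0^{t_+}.
\end{equation}
In the situations of Lemma \ref{lem:short},
\begin{equation}\label{Zbound}
\partial_{f_1}\cdots\partial_{f_j}Z=O(R^C\delta),\quad\text{and }O(\eps)\text{ if one direction is absent.}
\end{equation}
We will apply to $Z$ the fourth-order operator
\[
\Dc G(u)=\partial_{\bar z_1}^2\partial_{z_3}^2\,G\big(u+z_1g_1(0)+z_3g_3(0)\big)\Big|_{z=0}.
\]
The answer involves
\begin{gather*}
\psi(u)=\partial_u^2\partial_{\bar u}^2\big(|u|^{\kappa-2}u\big)=c_\kappa|u|^{\kappa-6}u,\qquad c_\kappa>0,\\
\Theta(x)=\int_\R\varphi(x-2t)^2\varphi(x-6t)^2\varphi(x-8t)\,dt,\qquad
w(u)=\int_\R\Theta\Big(\frac{x-y}\ell\Big)\psi(u(x))\,dx .
\end{gather*}
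The function $\Theta$ is smooth, nonnegative, compactly supported and nonzero.

\begin{lemma}[\textbf{Five-wave resonance}]\label{lem:res}\mbox{}\\
Suppose that on $I\times[-R,R]$ the solution with datum $u$ satisfies
\begin{equation}\label{regular}
|u(t,x)|<\varrho(x),\qquad |u(t,x)-u(t',x')|\leq R\big(|t-t'|+|x-x'|\big)^\alpha+k^{-1}.
\end{equation}
Then, for every $f\in L^2$,
\[
\frac k\ell\,\Dc Z=w+O(k^{-1/100}),\qquad \frac k\ell\,\partial_f\Dc Z=\partial_fw+O\big(k^{-1/100}\|f\|_2\big).
\]
\end{lemma}

\begin{proof}
Let $\|f\|_2=1$ and $v=\partial_fu$. Apply $\partial_f\Dc$ under the integral in \eqref{Z}. By Lemma \ref{lem:short}(3), the terms in which some packet derivative is not replaced by its free wave contribute $O(R^C\delta^{3/2})$. The remaining term is
\[
\int_{\rm slot}\int_{|x|\leq R}\bar g_4\,\bar g_1^2\,g_3^2\;\psi'(u(t))v(t)\,dx\,dt+O(\eps).
\]
Insert \eqref{shape}, at a cost $O(R^C\delta k^{-1/3})$. The phases cancel, because
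\[
1+1+4=3+3,\qquad 1^2+1^2+4^2=3^2+3^2 .
\]
By \eqref{regular}, replacing $u(t)$ by $u(0)$ costs $O(R^C\delta k^{-1/20})$.

Next we replace $v(t)$ by $f$. At each time, $v(t)$ is paired with functions $\xi$ which are products of bumps and of entries of $\psi'(u(0))$. Let $\xi_*$ be $\xi$ mollified at scale $k^{-1/8}$. Then $\|\xi-\xi_*\|_2\lesssim k^{-1/80+C\eta}$ and $\|h\xi_*\|_2\lesssim k^{1/4+C\eta}$. Since $t\leq k^{-1/2}$, equation \eqref{lin} gives
\[
|\scal{\xi,v(t)-f}|\lesssim k^{-1/80+C\eta}.
\]

The time integral of the product of the bumps is $(\ell/k)\Theta((x-y)/\ell)$. As $k\delta/\ell\leq k^{3\eta}$, the second formula follows. The first is proved in the same way, without $v$.
\end{proof}

\section{Observability of the linearized flow}\label{sec:obs}

\begin{proposition}[\textbf{Observability}]\label{pro:obs}\mbox{}\\
Let $0<t_1\leq T$. There is a deterministic set $\Pc$ of at most $N^3$ Schwartz functions, with $\|f\|_2\lesssim1$ and $\|h^{1/2}f\|_2\lesssim N$, such that the following event is overwhelming, uniformly in $t_1$. Every solution of
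\[
\partial_tv=-ihv+Av+\rho,\qquad v(0)=0,
\]
on $[0,t_1]$ satisfies
\begin{equation}\label{obs}
\|v\|_{L^\infty L^2}\leq N^{100}\Big(\max_{f\in\Pc}|\scal{f,v(t_1)}|+\|\rho\|_{L^1L^2}\Big).
\end{equation}
\end{proposition}

In this section the packets have $k=N$, $\ell=N^{-\eta}=T^{-100}$ and $\delta=R^2/N$. The set $\Pc$ consists of $g_4(t_1)$ and $ig_4(t_1)$ for all centers
\[
t_c\in\delta(\Z+\tfrac12)\cap[0,t_1],\qquad y\in N^{-1}\Z\cap[-R/2,R/2].
\]
Call $v$ \emph{hidden} if $\|v\|_{L^\infty L^2}=1$ and the bracket in \eqref{obs} is at most $N^{-100}$. We must exclude hidden solutions. We extend them by zero to negative times.

\subsection{Reduction to few dimensions}

\begin{lemma}[\textbf{Finite-dimensional approximation}]\label{lem:finite}\mbox{}\\
There is an integer $r=r(\eta)$ with the following property. Let $t_0\in[0,t_1]$, and let $A^0(t,x)$ be a real-linear coefficient on $[t_0-r\tau,t_0]\times\R$ with $|A^0|\lesssim R\one_R$. There is a space $\Ec\subset L^2$ of dimension $O(T^{10})$, depending only on $t_0$ and $A^0$, such that, if $|A-A^0|\lesssim\eps$ on this strip, every hidden $v$ admits $q\in\Ec$ with
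\begin{equation}\label{approx}
\|q\|_2\leq T^2,\qquad \sup_{0\leq t\leq\tau}\|\one_Re^{-ith}(v(t_0)-q)\|_2\lesssim N^{-100}.
\end{equation}
\end{lemma}

\begin{proof}
For $S\in L^2([-1,t_0-r\tau]\times[-R,R])$, let $v_S$ solve
\[
\partial_tv_S=-ihv_S+\one_{[t_0-r\tau,t_0]}(t)A^0v_S+S,\qquad v_S(-1)=0 .
\]
Since $Rr\tau\ll1$, we have $\|v_S(t)\|_2\lesssim T^{1/2}\|S\|$.

Let $\Pi$ be the spectral projector $\one(D^2+x^2\leq T^{10})$. All derivatives of $V$ are bounded, so $e^{ith}$ is bounded on the domain of each power of $D^2+x^2$ for $|t|\leq1$. Hence $(D^2+x^2)^je^{ith}\chi(D/M)\one_R$ has norm $O(M^{2j})$. As $M^2=T^8$, it follows that
\begin{equation}\label{low}
\|\one_R\chi(D/M)e^{-ith}(1-\Pi)\|=O(n^{-\infty}),\qquad |t|\leq1 .
\end{equation}

Let $K$ be the space of sources such that $\Pi v_S(t_0-i\tau)=0$ for $0\leq i\leq r$. Its codimension is $O(T^{10})$. For $S\in K$, set
\[
m_i=\sup_{t_0-i\tau\leq t\leq t_0+\tau}\|\one_Rv_S(t)\|_2 .
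\]
Let $i<r$ and let $t$ lie in this interval. By \eqref{high}, only the sources in $[t-\tau,t]$ contribute appreciably to $\one_R(1-\chi(D/M))v_S(t)$. For $\one_R\chi(D/M)v_S(t)$, use Duhamel's formula from the last time $t_0-i'\tau\leq t$, $i'\geq0$, together with \eqref{low}. These two estimates give
\[
m_i\lesssim R\tau\,m_{i+1}+O(n^{-\infty})\|S\| .
\]
For $r$ large enough, therefore, $m_0\lesssim N^{-101}\|S\|$.

Put $\Ec=\{v_S(t_0):S\in K^\perp\}$. Given a hidden $v$, let $S$ be the restriction of $\one_RAv$ to $t\leq t_0-r\tau$. Then $\|S\|\lesssim RT^{1/2}$ and $\|v(t_0)-v_S(t_0)\|_2\lesssim N^{-100}$. Take $q=v_{S'}(t_0)$, where $S'$ is the projection of $S$ on $K^\perp$.
\end{proof}

\subsection{Thermal waves reveal hidden solutions}
Let $J=\lfloor N^{1/4}\rfloor$, so that $2J\delta\leq N^{-1/2}$.

\begin{lemma}[\textbf{Local observability}]\label{lem:local}\mbox{}\\
Let $t_0\in\delta\Z$ with $0\leq t_0\leq t_1-J\delta$, and let $y\in N^{-1}\Z\cap[-R/2,R/2]$. With overwhelming probability, uniformly in $t_0,t_1,y$, every hidden $v$ satisfies
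\begin{equation}\label{local}
\Big|\int_\R\Theta\Big(\frac{x-y}\ell\Big)\psi'(u(t_0))v(t_0)\,dx\Big|\leq2N^{-1/200}.
\end{equation}
\end{lemma}

\begin{proof}
We regard $u(t_0)$ as the datum. Its law is bounded by $C\mu_0$, so it suffices to estimate the probability of failure within $\Gc$ under $\mu_0$. For $1\leq j\leq J$, let $g_{j,1},g_{j,3},g_{j,4}$ be the packets at $y$ with slot $[t_0+(j-1)\delta,t_0+j\delta]$. Let $Z_j$ be the functional \eqref{Z} for the window $[t_0,t_0+j\delta]$.

\medskip\noindent\textbf{Step 1, isolating Gaussian variables.}
We have $N^{-4}\sum_{j,i}\|h^{1/2}g_{j,i}\|_2^2\leq1$. The covariance $h^{-1}$ therefore dominates that of the sum below, and we may write
\[
u(t_0)=u^0(t_0)+N^{-2}\sum_{j=1}^J\big(z_{j,1}g_{j,1}(t_0)+z_{j,3}g_{j,3}(t_0)\big),
\]
where the $z_j\in\C^2$ are standard Gaussians, independent of each other and of $u^0(t_0)$. Let $u^z$ be the corresponding solution. Call $z$ moderate if $|z_j|\leq N^{1/2}$ for all $j$. This event is overwhelming.

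For moderate $z$, \eqref{shape} and Lemma \ref{lem:short}, whose proof gives an $O(1)$ bound for first derivatives, show that $|u^z-u^0|\lesssim N^{-5/4}$ on $[t_0,t_0+J\delta]\times\R$. Thus, if $\Gc$ holds for one moderate $z$, then \eqref{regular} holds for all of them. We fix $u^0$ with this property.

Before $t_0$ the added packets are absent. Since $R(r\tau)^{1/2}\ll1$, the proof of Lemma \ref{lem:short}(2) gives $|A-A^0|\lesssim\eps$ on $[t_0-r\tau,t_0]\times\R$, where $A^0=-i\one_R\Nc'(u^0)$. Lemma \ref{lem:finite} provides a space $\Ec$ that is \emph{independent of $z$}. Choose an $N^{-100}$-net of its ball of radius $T^2$, with $\exp(O(T^{10}\log N))$ elements.

\medskip\noindent\textbf{Step 2, one element of the net.}
Let $q$ belong to the net and satisfy
\begin{equation}\label{large}
|\partial_qw(u^0(t_0))|\geq N^{-1/200}.
\end{equation}
Let $O_j(z_1,\dots,z_j)$ be $\partial_qZ_j(u^z(t_0))$ with $z_{j+1},\dots,z_J$ set to zero. For moderate $z$, restoring these variables changes its value by $O(N\eps)$, by \eqref{Zbound}.

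Fix moderate $z_1,\dots,z_{j-1}$ and expand $O_j$ to fourth order in $z_j$. The added packets are absent at $t_0$, so they change $\partial_qw$ by $O(\eps)$. By Lemma \ref{lem:res}, the coefficient of $\bar z_{j,1}^2z_{j,3}^2$ has modulus $\gtrsim N^{-9-\eta-1/200}$. By \eqref{Zbound}, the remainder is $O(N^{-11+C\eta})$ for $|z_j|\leq1$.

By equivalence of norms there is $c_0>0$ such that every polynomial $P(z_j,\bar z_j)$ of degree at most four, with a coefficient of modulus at least one, satisfies
\[
\mathbb P\big(|z_j|\leq1,\ |P|\geq c_0\big)\geq c_0 .
\]
Hence $|O_j|\geq2N^{-10}$ with conditional probability at least $c_0$. Conditioning successively, we find
\[
\mathbb P\Big(z\text{ is moderate and }\max_j|\partial_qZ_j(u^z(t_0))|\leq N^{-10}\Big)\leq(1-c_0)^J .
\]
Since $T^{10}\log N\ll J$, we can take a union bound. With overwhelming probability, every $q$ in the net that obeys \eqref{large} has $\max_j|\partial_qZ_j|>N^{-10}$.

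\medskip\noindent\textbf{Step 3, hidden solutions.}
Let $v$ be hidden. The function $t\mapsto\int\bar g_{j,4}(t)v(t)$ has derivative $\int\bar g_{j,4}(Av+\rho)$. It vanishes at $0$, is $O(N^{-100})$ at $t_1$, and varies by $O(N^{-100})$ outside the slot. On the window, $v$ differs by $O(N^{-100})$ from the solution of \eqref{lin} with datum $v(t_0)$. By \eqref{Z}, therefore, $\partial_{v(t_0)}Z_j=O(N^{-100})$.

Choose $q$ in the net such that \eqref{approx} holds. By Duhamel's formula, the solution of \eqref{lin} with datum $v(t_0)-q$ remains $O(N^{-100})$ in $L^2([-R,R])$ on the window. Hence
\[
\max_j|\partial_qZ_j|\lesssim N^{-99},\qquad \partial_qw(u^0(t_0))=\partial_{v(t_0)}w(u(t_0))+O(N^{-99}).
\]
By Step 2, \eqref{large} fails for this $q$. This proves \eqref{local}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:obs}]
If $t_1\leq N^{-1/2}$, Gronwall's lemma suffices. Otherwise, assume $\Gc$ and the conclusion of Lemma \ref{lem:local} for all $t_0,y$. Suppose that $v$ is hidden, and set $v^\flat=\chi(D/M)v$. By \eqref{high} and the equation,
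\[
\|\one_R(v-v^\flat)(t)\|_2\lesssim R\tau,\qquad \|\partial_xv^\flat\|_2\lesssim M,\qquad
\|\one_R(v^\flat(t)-v^\flat(t'))\|_2\lesssim M^2|t-t'|+N^{-100}.
\]
On $\Gc$, the $C^\alpha$ norm of $\psi'(u)$ is $O(R)$. Hence $Y=\psi'(u)v$ changes by $O(R^2\tau)$ in $L^2([-R/2,R/2])$ under translations by $O(\ell)$ in space and by $O(N^{-1/2})$ in time.

The integral in \eqref{local} is $O(R/\ell)$-Lipschitz in $y$, so it is $O(N^{-1/200})$ for all $|y|\leq R/2$. Comparing $Y(t)$ with the local averages of $Y(t_0)$, for a nearby $t_0$, gives
\[
\|\one_{R/2}Y(t)\|_2\lesssim R^2\tau+R\ell^{-1}N^{-1/200}\lesssim R^2\tau,\qquad 0\leq t\leq t_1 .
\]
Both singular values of $\psi'(u)$ are comparable to $|u|^{\kappa-6}$, so $|Av|\lesssim|u|^4|Y|\leq R|Y|$. Together with \eqref{Nbound}, this yields $\|Av(t)\|_2\lesssim R^3\tau$. Duhamel's formula now gives $1\lesssim R^3\tau T$, which is false for large $n$.
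\end{proof}

\section{Integration by parts along long trajectories}\label{sec:ibp}

The next proposition says that, inside an expectation, a perturbation that has not yet reached the origin may be propagated by the free flow.

\begin{proposition}[\textbf{Long-time integration by parts}]\label{pro:ibp}\mbox{}\\
Let $0<t_1\leq T$. Let $e$ be a Schwartz function with $\|e\|_2\lesssim1$ and $\|h^{1/2}e\|_2\lesssim N$, such that $e(t)=e^{-ith}e$ is absent on $[0,t_1]$. Let $b,c$ be real functions, $C^1$ along $L^2$, such that $|b|+\|\nabla b\|_2$ and $|c|+\|\nabla c\|_2$ are $O(N)$ in $L^4(\mu)$. Then
\[
\E\big[b\,(c\circ\Phi_{t_1})\,H_e\big]
=\E\big[(\partial_eb)\,c\circ\Phi_{t_1}+b\,(\partial_{e(t_1)}c)\circ\Phi_{t_1}\big]+O(N^{-100}).
\]
\end{proposition}

\begin{proof}
\textbf{Step 1, a correcting vector field.}
Let $\Hc=L^2([0,t_1]\times\R)$. Let $\bV\rho$ be the solution of \eqref{lin} with source $\rho\in\Hc$ and zero datum. Then $p=\bV^*\xi$ solves
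\[
\partial_tp=-ihp-A^*p-\xi,\qquad p(t_1)=0,
\]
and $ip$ solves \eqref{lin} with source $-i\xi$. The reversed trajectory $\bar u(t_1-t)$ has the same law as $u$. So Proposition \ref{pro:obs} applies to $p$, with a family of test functions at time $0$ that we again call $\Pc$.

For $\zeta\in\R^{\Pc}$, let $\bJ\zeta\in\Hc$ be the solution of \eqref{lin} with datum $\sum_f\zeta_ff$. Then $\bJ^*\xi=(\scal{f,p(0)})_{f\in\Pc}$, and \eqref{obs} gives
\[
\|\bV^*\xi\|\leq TN^{100}\big(|\bJ^*\xi|+\|\xi\|\big).
\]
Set $\bB=1+\bJ\bJ^*$ and $\gamma=\|\bB^{-1/2}\bV\|$. The event $\gamma\leq N^{101}$ is thus overwhelming.

Let $\rho=Ae(\cdot)$, so that $\|\rho\|\lesssim\eps$. Let $\zeta$ minimize $|\zeta|^2+\|\bJ\zeta+\bV\rho\|^2$. Then
\begin{equation}\label{normal}
v:=\bJ\zeta+\bV\rho=\bB^{-1}\bV\rho,\qquad \zeta=-\bJ^*v .
\end{equation}
The vector field $X=e+\sum_f\zeta_ff$ satisfies exactly
\begin{equation}\label{shadow}
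\partial_Xu(t)=e(t)+v(t).
\end{equation}

Assume $\gamma\leq2N^{101}$, and put $p=\bV^*v$. Then $|\zeta|,\|v\|\leq\gamma\|\rho\|$ and $\|p\|\leq\gamma^2\|\rho\|$. Treating $Av$ and $A^*p$ as sources in \eqref{Str}, we get
\begin{equation}\label{small}
|\zeta|+\|v\|_\Sc+\|p\|_\Sc\lesssim N^{205}\eps .
\end{equation}

\medskip\noindent\textbf{Step 2, the divergence of $X$.}
We still assume $\gamma\leq2N^{101}$. A variation $\omega\in\Sc$ of the trajectory changes $A$ by $A'[\omega]=-i\Nc''(u)(\omega,\cdot)$. It changes $\bV$ by $\bV A'[\omega]\bV$ and $\bJ$ by $\bV A'[\omega]\bJ$. Define
\[
\bM_1\omega=A'[\omega]\big(e(\cdot)+v\big),\qquad \bM_2\omega=A'[\omega]^*p .
\]
By \eqref{Nbound} and \eqref{small}, these operators from $\Sc$ to $\Hc$ have norm $O(N^{206}\eps)$. Differentiating \eqref{normal} gives
\[
v'=\bJ\zeta'+\bV\bM_1\omega,\qquad \zeta'=-\bJ^*(v'+\bM_2\omega).
\]
For every $\omega\in\Sc$, this system has the solution $\zeta'=\bZ\omega$, $v'=\bG\omega$, where
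\[
\bZ=-\bJ^*\bB^{-1}(\bV\bM_1+\bM_2),\qquad \bG=\bB^{-1}\bV\bM_1-\bJ\bJ^*\bB^{-1}\bM_2 .
\]
Hence $|\zeta'|+\|v'\|\lesssim N^{307}\eps\|\omega\|_\Sc$. The function $v'$ solves \eqref{lin} with source $\bM_1\omega$, so \eqref{Str} yields
\[
\|\bG\|_{\Sc\to\Sc}\lesssim N^{310}\eps .
\]

The directions $f\in\Pc$ produce the variations $\omega$ given by $\bJ$. Therefore
\[
\sum_{f\in\Pc}\partial_f\zeta_f=\Tr(\bZ\bJ)=\Tr(\bJ\bZ),\qquad \bJ\bZ=\bG-\bV\bM_1 .
\]
For $\bV$ we only have Gronwall's bound $\|\bV\|_{\Hc\to\Sc}\leq e^{O(RT)}$. However, $\bM_1$ is multiplication by a matrix in $L^1_tL^\infty_x$. For any $z\in\C$, inverting $1+z\bV\bM_1$ on the complexification of $\Sc$ thus amounts to solving a well-posed linear Cauchy problem. Lemma \ref{lem:trace} applies, with rank at most $N^3$, and gives
\begin{equation}\label{div}
\Big|\sum_f\partial_f\zeta_f\Big|\lesssim N^3\cdot N^{310}\eps\cdot RT\leq N^{314}\eps .
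\end{equation}

\medskip\noindent\textbf{Step 3, conclusion.}
Let $\vartheta=\chi(\gamma^2/N^{202})$. We have
\[
\gamma^2=\sup_{\|\rho'\|=1}\ \min_\zeta\big(|\zeta|^2+\|\bJ\zeta+\bV\rho'\|^2\big).
\]
The derivative of the minimum along $\omega$ is $2\scal{p_{\rho'},A'[\omega]v_{\rho'}}_\Hc$, where $v_{\rho'},p_{\rho'}$ are defined as in Step 1. Hence $\vartheta$ is Lipschitz along the span of $e$ and $\Pc$. By \eqref{shadow} and the bounds of Step 1, $\partial_X\vartheta$ is bounded by a power of $N$. Both $\partial_X\vartheta$ and $1-\vartheta$ vanish on an overwhelming event.

Let $\Psi=b\,(c\circ\Phi_{t_1})$. Apply \eqref{IBP} to $\vartheta\Psi$ in the direction $e$, and to $\vartheta\Psi\zeta_f$ in each direction $f$. All terms are integrable by Gronwall's bound. Summing gives
\[
\E[\partial_X(\vartheta\Psi)]=\E\Big[\vartheta\Psi\Big(H_e+\sum_f\zeta_fH_f-\sum_f\partial_f\zeta_f\Big)\Big].
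\]
By \eqref{small} and \eqref{div}, the two sums contribute $O(N^{-100})$. By \eqref{shadow},
\[
\partial_X\Psi=(\partial_{e+v(0)}b)\,c\circ\Phi_{t_1}+b\,\scal{(\nabla c)\circ\Phi_{t_1},e(t_1)+v(t_1)},
\]
and the terms containing $v$ also contribute $O(N^{-100})$. Removing $\vartheta$ from the remaining terms costs $O(n^{-\infty})$.
\end{proof}

\section{Weak mixing}\label{sec:mixing}

Let $F$ be an eigenfunction of the original flow, with frequency $\theta$. Since $|F|$ is invariant, $F\one_{\{|F|\leq K\}}$ is an eigenfunction for every $K$. We may thus assume $|F|\leq1$. For the truncated flow,
\begin{equation}\label{eigen}
F\circ\Phi_t=e^{i\theta t}F\quad\text{almost surely on }\Gc,\qquad |t|\leq2T .
\end{equation}
Fix $y\in\R$ and $0<\ell\leq1$, independent of $n$. In this section the packets have $k=n$, $\delta=R^2/n$ and $t_c=\delta/2$. The window is the slot $[0,\delta]$.

\subsection{Eigenfunctions ignore single packets}
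Call a real function $c$ \emph{admissible} if it satisfies the hypothesis of Proposition \ref{pro:ibp} and the following locality condition: $\|\partial_fc\|_{L^4(\mu)}\lesssim N\eps$ whenever $f=g_j(t)$ or $ig_j(t)$ with $2\delta\leq|t|\leq T$. The free evolution of such an $f$ is absent on the slot.

\begin{lemma}[\textbf{Incoming packets}]\label{lem:mart}\mbox{}\\
Let $e=g_j(0)$ or $ig_j(0)$. If $c$ and $b=\partial_e^*c$ are admissible, then
\[
|\E[Fb]|\lesssim R\,n^{-(a+1)/2}\|b\|_{L^2(\mu)}+N^{-50}.
\]
\end{lemma}

\begin{proof}
Let $2\delta\leq t\leq T$ and $\hat e=e^{ith}e$. The free evolutions of $\hat e$ and $h\hat e$ are absent on $[0,t]$. By Duhamel's formula and \eqref{Nbound}, $H_e\circ\Phi_t=H_{\hat e}+O(\eps)$. Proposition \ref{pro:ibp} gives
\[
\E[b\,(b\circ\Phi_t)]=\E\big[b\,(cH_e-\partial_ec)\circ\Phi_t\big]
=\E[(\partial_{\hat e}b)\,c\circ\Phi_t]+O(N^{-100})=O(N^{-100}).
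\]
Let $m=\lfloor T/2\delta\rfloor\sim n^{a+1}/(2R^2)$. By invariance and \eqref{eigen},
\[
\E[Fb]=\E\Big[F\cdot\frac1m\sum_{j=0}^{m-1}e^{2i\theta j\delta}\,b\circ\Phi_{2j\delta}\Big]+O(n^{-\infty}).
\]
The squared $L^2$ norm of the average is at most $\|b\|^2/m+O(N^{-100})$.
\end{proof}

By time reversal, the same bound holds for outgoing packets. In that version $e=g_j(\delta)$ or $ig_j(\delta)$, the functions $b,c$ are regarded as functions of $u(\delta)$, and the directions $f$ are transported to time $\delta$ by the free flow.

\subsection{Brackets}
Write $LB$ for the derivative of $B$ along the flow, so that $B\circ\Phi_t-B=\int_0^t(LB)\circ\Phi_{t'}\,dt'$. Set
\[
\{B,B'\}=\scal{\nabla B,-i\nabla B'},\qquad \dd_Bc=\{c,B\}+2c\,LB .
\]
For $B_e(u)=\scal{ie,u}$, with $e$ Schwartz, we have $\{c,B_e\}=\partial_ec$ and $LB_e=-H_e/2$. Thus
\begin{equation}\label{dlinear}
\dd_{B_e}=-\partial_e^* .
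\end{equation}
The flow is symplectic, so $\dd_{B\circ\Phi_t}(c\circ\Phi_t)=(\dd_Bc)\circ\Phi_t$.

If $B$ and $LB$ are $C^1$ along $L^2$, we may differentiate $\{B,B_e\}\circ\Phi_t=\{B\circ\Phi_t,B_e\circ\Phi_t\}$ in $t$. This gives
\begin{equation}\label{LB}
L\partial_eB=\partial_eLB+\{B,LB_e\}.
\end{equation}
By \eqref{LB} and the Leibniz rule,
\begin{equation}\label{comm}
[\dd_{B_e},\dd_B]\,c=\{c,\partial_eB\}+2c\big(\partial_eLB+\{B,LB_e\}\big)=\dd_{\partial_eB}\,c .
\end{equation}

A \emph{cylinder function} is a smooth function of finitely many coordinates $\scal{e,u}$, $e\in C_c^\infty$, that is bounded with all its derivatives. Let
\[
w_n=(n/\ell)\,\Dc Z,
\]
and denote its real and imaginary parts by $w_n^1,w_n^2$.

\begin{lemma}[\textbf{The resonant bracket annihilates $F$}]\label{lem:bracket}\mbox{}\\
For every real cylinder function $G$ and every real $\Psi\in C_c^\infty(\R^2)$,
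\[
\E\big[F\,\dd_{\Psi(w_n)}G\big]\to0\qquad(n\to\infty).
\]
\end{lemma}

\begin{proof}
By antisymmetry of the bracket,
\[
\dd_{\Psi(w_n)}G=\sum_{i=1}^2\dd_{w_n^i}\big(G\,\partial_i\Psi(w_n)\big).
\]
Fix $i$ and let $c=G\,\partial_i\Psi(w_n)$. By \eqref{Zbound} and $n\delta=R^2$, the derivatives of $c$ up to order six, along directions as in Lemma \ref{lem:short}, are $O(R^C)$.

By \eqref{Z}, $w_n^i$ is a fixed linear combination, multiplied by $n/\ell$, of functions
\[
\partial_{e_1}\cdots\partial_{e_4}B^{\rm out},\qquad B^{\rm out}=B_{e'}\circ\Phi_\delta .
\]
Here $e_1,\dots,e_4$ are incoming packets and $e'$ is $g_4(\delta)$ or $ig_4(\delta)$. We have $LB^{\rm out}=-\frac12H_{e'}\circ\Phi_\delta$. By Lemma \ref{lem:short} and the comment following it, \eqref{LB} applies inductively to these derivatives. In particular $Lw_n$ is bounded in $L^2(\mu)$ by a power of $n$.

By \eqref{comm}, $\dd_{w_n^i}c$ is a sum of $O(1)$ terms of the form $O(n)\,b$. Each $b$ is obtained by applying to $c$, in some order, the five operators
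\[
\partial_{e_j}-H_{e_j}\quad(1\leq j\leq4),\qquad
\dd_{B^{\rm out}}=\partial_{X^{\rm out}}-H_{e'}\circ\Phi_\delta,\qquad X^{\rm out}=(d\Phi_\delta)^{-1}e' .
\]

We estimate $b$. By Lemma \ref{lem:short}, $X^{\rm out}$ and its derivatives along $\Ac$ are $O(R^C)$ in $\Ac$. A factor $H$ that is not differentiated is $O(n)$ in every $L^q(\mu)$. A differentiated factor $H$ is $O(n^2R^C)$, and it uses at least two of the five operators. Hence
\[
\|b\|_{L^2(\mu)}\lesssim R^Cn^5 .
\]

We next check admissibility. One more derivative, in any $L^2$ direction, costs at most $n^2R^C$. Now take a direction $f$ from the definition of admissibility. It changes $w_n$, $X^{\rm out}$, $G$ and their derivatives by $O(nR^C\eps)$, by Lemma \ref{lem:short}(2) and \eqref{Zbound}. It changes the factors $H$ and their derivatives by $O(n^2R^C\eps)$, using also \eqref{orth}. So $b$, and the function obtained from the first four operators, are admissible. By the backward version of Lemma \ref{lem:short}, they are also admissible as functions of $u(\delta)$.

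The last operator applied is $-\partial^*$ for an incoming packet at time $0$, or for an outgoing packet at time $\delta$. Lemma \ref{lem:mart} or its reversed version therefore gives
\[
\big|\E[F\,\dd_{w_n^i}c]\big|\lesssim R^Cn^{6-(a+1)/2}+nN^{-50}.
\]
This tends to zero, because $C\eta<(a-11)/2$.
\end{proof}

\subsection{Proof of Theorem \ref{thm}}\label{sec:end}
For a function $K$ that is differentiable along the flow,
\[
e^{i\theta}K\circ\Phi_1-K=\int_0^1e^{i\theta t}(LK+i\theta K)\circ\Phi_t\,dt .
\]
Multiply by $F$ and use \eqref{eigen}. If $K$ and $LK$ are bounded in $L^2(\mu)$ by a power of $n$, we get $\E[F(LK+i\theta K)]=O(n^{-\infty})$. For $K=BG$ this reads
\begin{equation}\label{weak}
\E[F\,\dd_BG]=\E\Big[F\big(\{G,B\}-2B\,(LG+i\theta G)\big)\Big]+O(n^{-\infty}).
\end{equation}

\emph{We now return to the original flow and the original measure.} Fix a real cylinder function $G$. Let $\mathfrak B(B)$ be the expectation on the right of \eqref{weak}, computed for the original equation. It involves only $B$ and the derivatives of $B$ in finitely many fixed $C_c^\infty$ directions.

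By Lemma \ref{lem:res}, $w_n-w$ and its gradient are $O(n^{-1/100})$ on $\Gc$. Off $\Gc$, the gradient of $w_n$ is $O(R^C)$. Lemma \ref{lem:bracket} and \eqref{weak} thus give
\[
\mathfrak B(\Psi(w))=0\qquad\text{for all }y,\ \ell,\ \Psi .
\]
Normalize $\Theta((\cdot-y)/\ell)$ to have integral one, which only changes $\Psi$, and let $\ell\to0$. By \eqref{moments} and dominated convergence, $\mathfrak B(\Psi(\psi(u(y))))=0$. Since $\psi$ is a diffeomorphism of $\C\setminus\{0\}$,
\[
\mathfrak B\big(\Gamma(u(y))\big)=0\qquad\text{for every real }\Gamma\in C_c^\infty(\C\setminus\{0\}).
\]

For $\iota\in\C$, take
\[
\Gamma_j(z)=\operatorname{Re}(\bar\iota z)\,(1-\chi(j|z|))\,\chi(|z|/j).
\]
The gradients of $\Gamma_j$ are uniformly bounded, and $u(y)\neq0$ almost surely. Letting $j\to\infty$ gives $\mathfrak B(\operatorname{Re}(\bar\iota u(y)))=0$. Integrating in $y$, we obtain $\mathfrak B(B_e)=0$ for every $e\in C_c^\infty$.

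For the original flow, \eqref{weak} holds with $B=B_e$ and no error. By \eqref{dlinear},
\[
\E[F\,\partial_e^*G]=0\qquad\text{for all }e\in C_c^\infty\text{ and all cylinder functions }G .
\]
On lines parallel to $e$, the conditional measures of $\mu$ have positive $C^1$ densities with logarithmic derivative $-H_e$. The last identity says that $F$ has zero distributional derivative on almost every such line. So $F(u+e)=F(u)$ almost surely, for every $e\in C_c^\infty$.

The space $C_c^\infty$ is dense in the form domain of $h$, which is the Cameron--Martin space of $\mu_0$. By the Gaussian zero--one law \cite[Section 2.5]{Bog}, a function invariant under a dense subspace of Cameron--Martin shifts is almost surely constant. Since $\mu$ and $\mu_0$ are equivalent, $F$ is constant.\qed

\appendix

\section{Construction of the flow}\label{app:flow}

We prove Proposition \ref{pro:flow}. As in \cite{BB}, invariance is used to compare Galerkin approximations. The proof applies equally to the truncated equation.

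\medskip\noindent\textbf{Gaussian bounds.}
We have $h\gtrsim D^2+\scal x^s$. If $\scal{f,hf}\leq1$, the one-dimensional Sobolev inequality gives
\[
|f(x)|\lesssim\scal x^{-s/4},\qquad |f(x)-f(x')|\lesssim|x-x'|^{1/2},\qquad \|(e^{-ith}-1)f\|_\infty\lesssim|t|^{1/4}.
\]
The variance of a linear functional under $\mu_0$ is its squared norm on the form domain. The same pointwise bounds thus hold for the Gaussian field, in every $L^q(\mu_0)$. By Kolmogorov's criterion on unit intervals, $\|u\|_\infty$ has all moments. Since $s(\kappa-1)>4$, so do $\int|u|^\kappa$ and the $L^1\cap L^2$ norm of the nonlinearity, which we denote here by $\Nc(u)$.

\medskip\noindent\textbf{Galerkin approximation.}
Let $P_m=\one(h\leq m)$. The equation
\[
i\partial_tu^m=hu^m+P_m\Nc(P_mu^m)
\]
has a global flow. By Liouville's theorem it preserves the measure $\mu_m$ obtained by evaluating the potential energy at $P_mu$. Dominated convergence shows that $\mu_m\to\mu$ in total variation, that $\mu_m\leq C\mu_0$, and that
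\[
P_m\Nc(P_mu)-\Nc(u)\to0\quad\text{in }L^1(\mu_0;L^2).
\]

By invariance, $u^m$ solves \eqref{NLS} with an error that tends to zero in $L^1_{\rm loc}L^2$, in probability. Moreover, $\int_{-t}^t\|u^m\|_\infty^{\kappa-2}$ is bounded in probability. The $L^2$ energy estimate and Gronwall's lemma show that $u^m-e^{-ith}u_0$ is Cauchy in $C_{\rm loc}(\R;L^2)$, in probability. The limit $u$ has law $\mu$ at every time and solves \eqref{NLS}. The same estimate gives uniqueness, and hence the group property.

\medskip\noindent\textbf{Regularity.}
By the dispersive estimate and invariance, the Duhamel integral over a short time $t$ is pointwise $O(t^{1/2})$ in $L^q(\mu)$. Interpolating with the Gaussian bounds, we get, for nearby points,
\[
\|u(t,x)-u(t',x')\|_{L^q(\mu)}\lesssim_q\big(|t-t'|+|x-x'|\big)^{1/8}\scal x^{-s/8}.
\]
Apply Kolmogorov's criterion on unit squares, with $q$ large, and sum over the squares. This proves \eqref{moments}.\qed

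\section{A propagation estimate}\label{app:escape}

We prove Lemma \ref{lem:escape}. By conjugation and reflection, we may assume $t>0$ and $\supp\beta\subset(0,\infty)$. Choose $\nu>0$ with $s(a+1+\nu)<2$, and set
\[
\Lambda=k^{a+1+\nu},\qquad V_k=\chi(x/\Lambda)V,\qquad h_k=D^2+V_k .
\]
Then $k^{-2}V_k\to0$ uniformly, with all its derivatives.

Take $\phi\in C_c^\infty(0,\infty)$ equal to $1$ near $\{\xi^2:\xi\in\supp\beta\}$. Take $\beta_1\in C_c^\infty(c_1,c_2)$, with $c_1>0$, equal to $1$ near $\{\xi>0:\xi^2\in\supp\phi\}$. We use the semiclassical functional calculus \cite[Chapter 8]{DS} with parameter $1/k$. It states that $\phi(k^{-2}h_k)$ is a pseudodifferential operator with leading symbol $\phi(\xi^2+k^{-2}V_k)$, and that every further term in its expansion contains a derivative of $\phi$ at that point. The remainders are uniform on bounded sets of symbols. Thus $Q=\beta_1(D/k)\phi(k^{-2}h_k)$ satisfies
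\[
Q\beta(D/k)=\beta(D/k)+O(k^{-\infty}),\qquad [h_k,Q]=[V_k,\beta_1(D/k)]\,\phi(k^{-2}h_k)=O(k^{-\infty}).
\]

Let $\|f\|_2=1$, $v=e^{-ith_k}\beta(D/k)\one_Rf$ and $\tilde v=Qv$. For $t\leq4T\leq4k^a$ we have $\tilde v=v+O(k^{-\infty})$. The function $\tilde v$ solves the same equation up to $O(k^{-\infty})$, and its frequencies lie in $[c_1k,c_2k]$.

Take a real $g\in C_c^\infty(-3,-2)$ with $\int g^2=1$. Let $m(x)=\int_x^\infty g^2$ and $g_t=g((x-c_1kt)/R)$. Then
\[
\frac d{dt}\int m\Big(\frac{x-c_1kt}R\Big)|\tilde v|^2
=-\frac1R\scal{g_t\tilde v,(2D-c_1k)g_t\tilde v}+O(k^{-\infty})\leq O(k^{-\infty}).
\]
The integral is $O(k^{-\infty})$ at $t=0$. Hence $v=O(k^{-\infty})$ in $L^2(x\leq c_1kt-3R)$. This region contains $[-R,R]$ when $t\geq R^2/(2k)$.

The same computation, with an increasing weight moving at speed $3c_2k$, shows that $v=O(k^{-\infty})$ in $L^2(x\geq3c_2kt+3R)$. So $v=O(k^{-\infty})$ in $L^2(|x|\geq\Lambda)$. Since $V\lesssim\scal x^{1/2}$ and $\|\scal xv\|_2$ is bounded by a power of $k$, we obtain $(V-V_k)v=O(k^{-\infty})$ in $L^2$. By Duhamel's formula, $h_k$ may be replaced by $h$.\qed

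\section{A trace inequality}

\begin{lemma}[\textbf{Traces near Volterra operators}]\label{lem:trace}\mbox{}\\
Let $G,Q$ be bounded operators on a complex Banach space. Assume that $1+zQ$ is invertible for all $z\in\C$, that $\|G\|\leq\lambda$ with $\lambda>0$, and that $K=G-Q$ has rank at most $d$. Then
\[
|\Tr K|\leq4d\lambda\log\big(1+\|K\|/\lambda\big).
\]
\end{lemma}

\begin{proof}
For $|z|\leq1/(2\lambda)$,
\[
1+zQ=\big(1-zK(1+zG)^{-1}\big)(1+zG).
\]
Hence $\Delta(z)=\det(1-zK(1+zG)^{-1})$ is holomorphic and has no zeros on this disc. Its logarithm vanishes at $0$, has derivative $-\Tr K$ there, and has real part at most $d\log(1+\|K\|/\lambda)$. The Borel--Carath\'eodory inequality gives the result.
\end{proof}

\end{document}
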